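\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[bookmarks=false]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
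\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\title[$L$-values of fixed order modulo $p$]{Non-vanishing modulo $p$ of Dirichlet $L$-values for characters of fixed order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every odd prime $p$ and every even integer $d$, the value $L(0,\xi)$ is a $p$-adic unit for infinitely many Dirichlet characters $\xi$ of order $d$. This extends Hartung's theorem on class numbers of imaginary quadratic fields to every order for which $L(0,\xi)$ can be non-zero. As consequences, we obtain indivisibility results for class groups of real and imaginary cyclic fields. The proof concerns the ideal generated by the Fourier coefficients of an Eisenstein series of half-integral weight over a group ring. We bound its number of generators using modular forms, and we use Galois cohomology to show that no proper ideal with so few generators can contain the coefficients.
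\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}
Hartung proved that, for an odd prime $p$, infinitely many imaginary quadratic fields have class number prime to $p$ \cite{hartung} (see also \cite{horie}). By the class number formula, this says that $L(0,\xi)$ is a $p$-adic unit for infinitely many Dirichlet characters $\xi$ of order two. The heuristics of Cohen, Lenstra and Martinet \cite{CM} predict the same for characters of any even order. Odd orders do not arise, because a non-trivial character of odd order is even and has $L(0,\xi)=0$. In this paper, we prove the prediction of infinitude for every even order and every odd $p$.

Earlier work on the non-vanishing of these values modulo $p$ follows two lines. The first, which begins with Washington \cite{washington1978} and includes the work of Burungale--Sun \cite{BS}, considers all the characters of a large modulus, and does not produce characters of bounded order. The second, developed by Ono--Skinner \cite{OS}, Bruinier \cite{bruinier} and Kohnen--Ono \cite{KO}, considers the $L$-values of quadratic twists as the Fourier coefficients of a modular form of half-integral weight. It keeps the order bounded, but it needs the form to be non-zero modulo $p$. For a given form this holds outside a finite set of primes, and the difficulty is to say anything about the remaining ones. The corresponding difficulty for elliptic curves is discussed by Prasanna \cite{prasanna}.

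In the first part of this paper, we place the relevant Eisenstein series in a family over the group ring of a $p$-group of conductor $Q$, where $Q$ is a product of primes of Taylor--Wiles type. We prove that the Fourier coefficients of the family generate, modulo $p$, an ideal with at most $r$ generators, where $r$ \emph{does not depend on $Q$}.

In the second part, we use the fact that some of these coefficients are Stickelberger elements, and so are controlled by class groups. We choose $Q$ with $r+1$ prime factors in such a way that $r+1$ of the coefficients cut out independent conditions. By Krull's height theorem, the two parts are compatible only if the coefficients generate the unit ideal.

\subsubsection{The first derivative}
We outline the simplest case of the argument. Suppose that every coefficient of the Eisenstein series is divisible by $p$, and let $q \equiv 1 \pmod p$ be a prime. Differentiate the series with respect to a character of conductor $q$ and $p$-power order. Since the series itself is zero modulo $p$, the derivative is a mod-$p$ form with level $\Gamma_0(q)$ at $q$. For suitable $q$ it must be an old form, and there are only $r$ independent old forms. On the other hand, when the class group attached to a coefficient is cyclic, the derivative of that coefficient is governed by the Frobenius of $q$ in a Heisenberg extension. By the Chebotarev density theorem, these derivatives can be controlled independently for any finite set of coefficients. This gives more than $r$ independent forms. When the class groups are not cyclic the first derivatives vanish, and the ideal of coefficients takes their place.

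\subsection{Non-vanishing modulo $p$}
Throughout the paper, $p$ is an odd prime and we fix an isomorphism $\C \cong \C_p$. A \emph{unit} is a number of $p$-adic absolute value one, and $\omega$ is the Teichm\"uller character. Dirichlet characters, and their products, are primitive unless we specify a modulus.

\begin{thm}
\label{thm:order}
Let $d$ be a positive even integer. There are infinitely many odd Dirichlet characters $\xi$ of order exactly $d$ such that $L(0,\xi)=-B_{1,\xi}$ is a unit.
\end{thm}

We deduce this from a result about quadratic twists, in which local conditions may be imposed at any finite set of primes other than $p$.

\begin{thm}
\label{thm:twists}
Let $\eta$ be a Dirichlet character of order prime to $p$ such that $\eta^2$ is not a power of $\omega$. Let $S$ be a finite set of primes with $p\notin S$, and, for $\ell \in S$, let $\psi_\ell$ be a character of $G_{\Q_\ell}$ of order at most two. There are infinitely many quadratic Dirichlet characters $\psi$ such that
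\begin{enumerate}
\item $\psi|_{G_{\Q_\ell}}=\psi_\ell$ for all $\ell \in S$,
\item $\eta\psi$ is odd, and
\item $(1-\eta\psi(p))L(0,\eta\psi)$ is a unit.
\end{enumerate}
\end{thm}

Both factors in (3) are $p$-integral, so both are units. Condition (3) says that the Kubota--Leopoldt $p$-adic $L$-function of $\eta\psi\omega$ is a unit of the Iwasawa algebra.

\subsection{Applications to class groups}
Let $\sO$ be the ring of integers in the completion of the maximal unramified extension of $\Q_p$. For a character $\xi$ of order prime to $p$, let $K_\xi$ be the cyclic field that it cuts out, and let $(\Cl(K_\xi)\otimes\sO)^\xi$ be the $\xi$-eigenspace of its class group.

\begin{cor}
\label{cor:class}
Let $d>2$ be even and prime to $p$. There are infinitely many odd characters $\xi$ of order $d$, and infinitely many even ones, such that $(\Cl(K_\xi)\otimes\sO)^\xi=0$.

If $p\equiv 3\pmod 4$, there are infinitely many imaginary cyclic quartic fields, and infinitely many real ones, whose class number is prime to $p$.
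\end{cor}

\begin{rem}[Comparison with the quadratic case]
Theorem \ref{thm:twists} excludes $\eta=1$. In that case, versions of Hartung's theorem with local conditions are due to Wiles \cite{wiles}, with restrictions on the primes in $S$, and to Beckwith--Raum--Richter \cite{BRR}, for split primes. Their proofs use features of class numbers, namely their appearance in a trace formula and in a mock modular form. We use Hartung's theorem for the orders $d=2p^a$ in Theorem \ref{thm:order}.
\end{rem}

\begin{rem}[On the limits of the method]
We treat one prime of $\Q(\mu_d)$ above $p$ at a time, so we do not show in general that $p$ is prime to the full relative class number. We prove nothing for $p=2$, or about class groups of cyclic fields of odd degree, and we do not obtain the positive density that the heuristics predict.
\end{rem}

\subsection{Notation}
\label{subsec:setup}
Let $\F=\sO/p\sO=\bar\F_p$, and let $\p$ be the maximal ideal of the valuation ring of $\C_p$. We regard a Dirichlet character $\xi$ as the character of $G_\Q$ taking an arithmetic Frobenius at $\ell$ to $\xi(\ell)$. We write $L_N(s,\xi)$ for the $L$-function without its Euler factors at the primes dividing $N$. We put $e(z)=e^{2\pi i z}$ and $\zeta_N=e(1/N)$.

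Until Section \ref{subsec:proofs}, we fix a triple $(\chi,k,m)$, where
\begin{itemize}
\item $\chi$ is a Dirichlet character with $\chi^2\neq 1$ whose order and conductor $f$ are prime to $p$,
\item $k\ge 2$ is an integer with $\chi(-1)=(-1)^k$,
\item $m$ is a positive multiple of $8f$ that is prime to $p$.
\end{itemize}
Let $M=m^3$ and
\[
r=\dim M_{k+1/2}(\Gamma_1(M)).
\]
Let $\cN$ be the set of positive integers whose class modulo $m$ is the square of a unit. For a squarefree $t>0$, let $\chi_t$ be the character of $\Q(\sqrt t)$. If $t\in\cN$, then $\chi_t$ has conductor $t$ and is trivial on $G_{\Q_\ell}$ for all $\ell\mid m$. In this case we put
\[
\varphi_t=\chi\chi_t, \qquad \xi_t=\varphi_t\,\omega^{1-k}.
\]
The character $\varphi_t$ has conductor $ft$. The character $\xi_t$ is odd, and $\xi_t\ne\omega$ because $\chi^2\neq1$.

\begin{defn}
\label{defn:admissible}
Let $N\ge1$. An \emph{admissible level of depth $N$} is a product $Q=q_0\cdots q_s$ of distinct primes not dividing $m$ such that
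\[
q_j\equiv 1 \pmod{4p^{N+1}} \quad\text{and}\quad \chi(q_j)^2\ne1 \qquad (0\le j\le s).
\]
\end{defn}

Given such a $Q$, let $\Delta=(\Z/Q\Z)^\times\otimes\Z/p^N\Z$ and $\Lambda=\sO[\Delta]$. We write $[a]$ for the class of an integer $a$ in $\Delta$, and we put $[a]=0\in\Lambda$ if $(a,Q)>1$. We regard characters $\kappa$ of $\Delta$ as Dirichlet characters modulo $Q$, and as ring homomorphisms on $\Lambda$. Choosing a generator $1+X_j$ of the factor of $\Delta$ at $q_j$, we have
\[
\bar\Lambda:=\Lambda/p\Lambda=\F[X_0,\dots,X_s]/(X_0^{p^N},\dots,X_s^{p^N}).
\]
We let $\m$ be the maximal ideal of $\bar\Lambda$.

\part{The ideal of Fourier coefficients}
In this part, we construct the family of Eisenstein series and bound the number of generators of its ideal of coefficients (Theorem \ref{thm:generators}). Section \ref{sec:forms} contains the facts about forms of half-integral weight that give the bound. Section \ref{sec:eis} contains the construction, and relates the coefficients to Stickelberger elements.

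\section{Modular forms of half-integral weight}
\label{sec:forms}
In this section, we show that a certain space of mod-$p$ forms of level $MQ$ has dimension at most $r$. This is the counterpart, in half-integral weight, of the control of auxiliary primes in the method of Taylor and Wiles \cite{TW}.

\subsection{Conventions}
We follow \cite{shimura1973}. Let $\theta(z)=\sum_{n\in\Z}e(n^2z)$ and $j(\gamma,z)=\theta(\gamma z)/\theta(z)$ for $\gamma\in\Gamma_0(4)$. If $4\mid L$ and $\nu$ is an even character modulo $L$, then $M_{k+1/2}(L,\nu)$ is the space of holomorphic modular forms $g=\sum a_n(g)e(nz)$ that are fixed by the right action
\begin{equation}
\label{eq:action}
(g\circ\gamma)(z)=\nu(d)^{-1}j(\gamma,z)^{-2k-1}g(\gamma z), \qquad \gamma=\sm abcd\in\Gamma_0(L).
\end{equation}
The space $M_{k+1/2}(\Gamma_1(L))$ is the direct sum of these spaces over $\nu$. The operator $U_l$ is defined by $a_n(g|U_l)=a_{ln}(g)$.

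\subsection{Removing a prime from the level}
The relations in the next lemma are well known when $\nu^2=1$ (see \cite{kohnen,BP}). We include a proof because we need to know how they depend on $\nu$.

\begin{lem}
\label{lem:hecke}
Let $q\equiv1\pmod4$ be a prime not dividing $L$. There are operators $S$ and $T$, acting on $M_{k+1/2}(Lq,\nu)$ on the right, such that
\[
ST=q^2U_{q^2},\qquad (T-q)(T+1)=0,\qquad S^2=q^{2k+2}\nu(q)^2,
\]
and such that the image of $T+1$ is $M_{k+1/2}(L,\nu)$.
\end{lem}
\begin{proof}
In this proof we allow any $k\ge0$. Let $V$ be the space of forms fixed by $\Gamma_0(L)\cap\Gamma(q)$ under \eqref{eq:action}. The group $\SL_2(\F_q)$ acts on $V$. Let $\rho$ be the quadratic character modulo $q$. For $\epsilon\in\{1,\rho\}$, the subspace on which the upper triangular matrices act by $\epsilon(d)$ is $V_\epsilon=M_{k+1/2}(Lq,\nu\epsilon)$. Let $w=\sm0{-1}10$ and
\[
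T=\sum_{b\in\F_q}w\sm1b01.
\]
This operator preserves each $V_\epsilon$. By the Bruhat decomposition, $T^2=(q-1)T+q$ on $V_1$, and $T^2=\rho(-1)q=q$ on $V_\rho$. On $V_1$, the operator $T+1$ is the trace to $M_{k+1/2}(L,\nu)$.

Let $g\in V_\epsilon$ and $h(z)=g(z/q)$. If $\gamma=\sm abcd\in\Gamma_0(L)$ and $q\mid b$, then the formula for the theta multiplier gives
\[
j\left(\sm a{b/q}{qc}d,z/q\right)=\rho(d)j(\gamma,z).
\]
Hence $h\in V$, and the lower triangular matrices act on $h$ by $\epsilon\rho(d)$. Fix $\gamma_0=\sm abcd\in\Gamma_0(L)$ reducing to $w^{-1}$ modulo $q$, and define $g|W=h\circ\gamma_0$. Then $W$ exchanges $V_1$ and $V_\rho$, and
\[
g|WT=\sum_{b'\bmod q}h(z+b')=q\cdot g|U_q.
\]
So $S=WTW$ satisfies $ST=q^2U_{q^2}$.

The square of the transformation $z\mapsto(\gamma_0z)/q$ is given by
\[
\gamma_1=q^{-1}\sm ab{qc}{qd}^2\in\Gamma_0(Lq).
\]
Its lower right entry $bc+qd^2$ is congruent to $qd^2$ modulo $L$ and to $-1$ modulo $q$. The function $c_0=j(\gamma_1,z)/\big(j(\gamma_0,z)j(\gamma_0,(\gamma_0z)/q)\big)$ is constant, because its fourth power is, and it does not depend on $k$ or $\nu$. It follows that $W^2=\nu(q)c_0^{2k+1}$ on both $V_1$ and $V_\rho$. Therefore
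\[
S^2=WT\,W^2\,TW=q\,\nu(q)^2c_0^{4k+2}
\]
on $V_1$. To find $c_0^2$, take $k=0$ and $\nu=1$. We have $\theta|T=q\theta$ and $\theta|U_{q^2}=\theta$, so $\theta|S=q\theta$. This gives $c_0^2=q$.
\end{proof}

On a finite-dimensional space of forms that is stable under $U_{q^2}$, let $e_q$ be the projector onto the sum of the generalized eigenspaces of $U_{q^2}$ for the eigenvalues in $1+\p$.

\begin{prop}
\label{prop:old}
Suppose in addition that $q\equiv1\pmod p$ and $\nu(q)^2\not\equiv1\pmod\p$. Then
\[
M_{k+1/2}(Lq,\nu)|e_q=M_{k+1/2}(L,\nu)|e_q.
\]
\end{prop}
\begin{proof}
Write $U=ST$, and let $\sigma$ be the scalar $S^2$, so that $\sigma\not\equiv1\pmod\p$. The operators $T$ and $U$ are invertible, and $(UT^{-1})^2=\sigma$ gives $T^{-1}U=\sigma U^{-1}T$. Since $qT^{-1}=T-q+1$, we obtain
\begin{equation}
\label{eq:commute}
TU=(q-1)U+q\sigma U^{-1}T.
\end{equation}

If the proposition fails, there is a non-zero linear form $\lambda$ on $M_{k+1/2}(Lq,\nu)$ that vanishes on $M_{k+1/2}(L,\nu)$ and on the kernel of $e_q$. The operators act on linear forms on the left. The first vanishing gives $T\lambda=-\lambda$. The second shows that all the eigenvalues of $U$ on $P=\C[U]\lambda$ lie in $1+\p$. By \eqref{eq:commute} and induction on $n$, we have $TU^n\lambda\in P$ for all $n\geq0$, so $P$ is stable under $T$.

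Let $v\in P$ be an eigenvector of $U$, with eigenvalue $x$. If $Tv$ is a multiple of $v$, then it is $qv$ or $-v$, and so $x^2$ is $q^2\sigma$ or $\sigma$. If not, then \eqref{eq:commute} shows that $U^{-1}Tv\equiv (x/q\sigma)Tv$ modulo $\C v$, so $q\sigma/x$ is also an eigenvalue of $U$ on $P$. In both cases $\sigma\equiv1\pmod\p$, which is a contradiction.
\end{proof}

\subsection{Forms modulo $p$}
\label{subsec:modp}
Let $Q$ be an admissible level. Let $\Gamma_Q=\Gamma_1(M)\cap\Gamma_0(Q)$, and let $\Gamma_\Delta\subset\Gamma_Q$ be the subgroup of matrices with $[d]=1$. Let $\cM_Q$ and $\cM_\Delta$ be the $\sO$-modules of forms of weight $k+1/2$ on these groups whose Fourier coefficients lie in $\sO$.

We describe these modules geometrically, using \cite[Chapter 1]{katz}. Since $M\ge5$ and $p\nmid MQ$, the two groups give smooth proper modular curves $\cX_Q$ and $\cX_\Delta$ over $\sO$ with connected fibers. Each carries a Hodge bundle $\underline\omega$. The map $\cX_\Delta\to\cX_Q$ is Galois with group $\Delta$, acting by the diamond operators, and it is \'etale away from the cusps. A parabolic element of $\Gamma_Q$ has trace $2$, and so has $d\equiv1\pmod Q$. The map is therefore unramified at the cusps in characteristic zero, and it is \'etale everywhere by purity of the branch locus.

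The divisor of the weight one form $\theta^2$ is supported on the cusps. Let $Z$ be its closure in either curve, and let
\[
\cL=\underline\omega^{\otimes(k+1)}(-\lceil Z/2\rceil).
\]
The formation of $\cL$ commutes with pullback to $\cX_\Delta$. The Fourier expansion of $\theta$ is an invertible power series over $\Z$. By the $q$-expansion principle, multiplication by $\theta$ therefore identifies $\cM_Q$ with $H^0(\cX_Q,\cL)$ and $\cM_\Delta$ with $H^0(\cX_\Delta,\cL)$. In particular, both modules are free of finite rank and are stable under the diamond operators.

Let $\nu=\chi\chi_{-4}^k$, regarded as a character modulo $M$, where $\chi_{-4}$ is the character of $\Q(i)$.

\begin{prop}
\label{prop:dimension}
The space of $g\in\cM_\Delta/p\cM_\Delta$ such that
\begin{enumerate}
\item $g$ is fixed by $\Delta$,
\item the diamond operators in $(\Z/M\Z)^\times$ act on $g$ by $\nu$, and
\item $a_{q^2n}(g)=a_n(g)$ for all $n$ and all primes $q\mid Q$
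\end{enumerate}
has dimension at most $r$ over $\F$.
\end{prop}
\begin{proof}
By (1) and \'etale descent, $\theta g$ is a section of $\cL$ on the special fiber of $\cX_Q$. If $c$ is the number of cusps of $\cX_Q$, then $\deg Z=\deg\underline\omega$ gives
\[
\deg\cL\ge(k+\tfrac12)\deg\underline\omega-\tfrac c2>2\deg\underline\omega-c=\deg\Omega^1.
\]
Hence $H^1(\cX_Q,\cL)=0$, and $g$ lies in $\cM_Q/p\cM_Q$.

The diamond operators and the $U_{q^2}$ commute and preserve $\cM_Q$. Conditions (2) and (3) define a maximal ideal of the algebra that they generate, unless the space is zero. The dimension in question is at most the rank of the corresponding direct summand of $\cM_Q$. This rank is
\[
\sum_{\nu'\equiv\nu \bmod\p}\dim\ M_{k+1/2}(MQ,\nu')\Big|\prod_{q\mid Q}e_q,
\]
where $\nu'$ runs over characters modulo $M$. For $q\mid Q$, we have $\nu'(q)^2\equiv\chi(q)^2\not\equiv1\pmod\p$, because $\chi$ has order prime to $p$. The $e_q$ commute, so we may apply Proposition \ref{prop:old} to the primes $q\mid Q$ one at a time. It shows that each term is unchanged when the level $MQ$ is replaced by $M$. The sum is therefore at most $r$.
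\end{proof}

\section{Eisenstein series over the group ring}
\label{sec:eis}
Throughout this section, $Q$ is an admissible level of depth $N$.

\subsection{Stickelberger elements}
\label{subsec:stick}
Let $t\in\cN$ be squarefree and prime to $Q$. Define $\Theta_t$ and $\Theta_{t,k}$ in $\Lambda[1/p]$ by
\[
\kappa(\Theta_t)=L_Q(0,\xi_t^{-1}\kappa^{-1}),\qquad
\kappa(\Theta_{t,k})=L_Q(1-k,\varphi_t^{-1}\kappa^{-1})
\]
for all characters $\kappa$ of $\Delta$. We recall the Kummer congruence between them. It holds also for $Q=1$ and $\Lambda=\sO$.

\begin{lem}
\label{lem:kummer}
The elements $\Theta_t$ and $\Theta_{t,k}$ lie in $\Lambda$, and
\[
\Theta_{t,k}\equiv\big(1-\xi_t^{-1}(p)[p]^{-1}\big)\Theta_t\pmod{p\Lambda}.
\]
\end{lem}
\begin{proof}
Since $\xi_t\ne\omega$, there is an integer $c$ prime to $ftpQ$ with $\xi_t(c)\not\equiv c\pmod\p$. Consider the $c$-regularized Bernoulli measure on $\varprojlim_n(\Z/ftQp^n\Z)^\times$, which has values in $\Z_p$ \cite[Section 12.2]{washington}. Write $x_p$ for the image of $x$ in $\Z_p^\times$. The integral of $\varphi_t^{-1}(x)[x]^{-1}x_p^{k-1}$ is
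\[
-\big(1-\varphi_t^{-1}(c)c^k[c]^{-1}\big)\big(1-\varphi_t^{-1}(p)p^{k-1}[p]^{-1}\big)\Theta_{t,k},
\]
and the integral of $\xi_t^{-1}(x)[x]^{-1}$ is
\[
-\big(1-\xi_t^{-1}(c)c[c]^{-1}\big)\big(1-\xi_t^{-1}(p)[p]^{-1}\big)\Theta_t.
\]
The integrands are congruent modulo $p$, and the factors involving $c$ are congruent units. This gives the congruence and the integrality of $\Theta_{t,k}$. It also gives the integrality of $\Theta_t$ when $\xi_t$ is ramified at $p$. When it is not, the formula for $\Theta_t$ in terms of the first Bernoulli polynomial has denominators prime to $p$.
\end{proof}

\subsection{The family}
We start from Shimura's calculation of the Fourier expansion of an Eisenstein series attached to the cusp $0$ \cite{shimura1975}. Let $L$ be a multiple of $4$, and let $\lambda$ be a character modulo $L$, not necessarily primitive, with $\lambda(-1)=(-1)^k$. Write each $n\ge1$ as $n=tu^2$ with $t$ squarefree. Then
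\begin{equation}
\label{eq:shimura}
E_\lambda=\sum_{n\ge1}n^{k-\frac12}L_L(k,\lambda\chi_t)\bigg(\sum_{ab\mid u}\frac{\mu(a)\lambda(a)\chi_t(a)\lambda(b)^2}{a^kb^{2k-1}}\bigg)e(nz)
\end{equation}
lies in $M_{k+1/2}(L,\lambda\chi_{-4}^k)$.

To interpolate the coefficients, let $P_k(y)=(y\frac d{dy})^{k-1}\frac y{1-y}$, which lies in $\Z[\frac1{1-y}]$. For a squarefree $t\in\cN$, let $D=\mathrm{lcm}(ft,Q)$ and define
\[
C_t=t^{k-\frac12}D^{-k}\sum_{a\in(\Z/D\Z)^\times}\varphi_t(a)P_k(\zeta_D^a)[a].
\]
The Lipschitz formula $\sum_{n\in\Z}(x+n)^{-k}=\frac{(-2\pi i)^k}{(k-1)!}P_k(e(x))$, together with $\varphi_t(-1)=(-1)^k$, gives
\begin{equation}
\label{eq:interpolate}
\kappa(C_t)=\frac{2(k-1)!}{(-2\pi i)^k}\,t^{k-\frac12}L_Q(k,\varphi_t\kappa).
\end{equation}

\begin{lem}
\label{lem:Ct}
Let $t\in\cN$ be squarefree.
\begin{enumerate}
\item We have $C_t\in\Lambda$.
\item If $C_t\in\Lambda^\times$, then $(1-\xi_t^{-1}(p))L(0,\xi_t^{-1})$ is a unit.
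\item If $t$ is prime to $pQ$ and $\xi_t(p)\ne1$, then $C_t\bar\Lambda=\Theta_t\bar\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The integer $D$ is not a power of $p$, so the $P_k(\zeta_D^a)$ are $p$-integral. Also $t^kD^{-k}$ is a unit. If $p\nmid t$, then $\zeta_D$ and $\sqrt t$ lie in $\sO^\times$ and we are done. If $p\mid t$, then the sum in the definition of $C_t$ lies in $\sO[\zeta_p][\Delta]$. The group $\Gal(\sO[\zeta_p]/\sO)$ acts through its quadratic character both on this sum and on $\sqrt t$. So the coefficients of $C_t$ lie in $\sO[1/p]$ and have valuation at least $-\frac12$, which means that they lie in $\sO$.

For the other two parts we use the identity
\begin{equation}
\label{eq:fourier}
P_k(\zeta)=-R^{k-1}\sum_{b=1}^R\frac{B_k(b/R)-B_k}{k}\,\zeta^b\qquad(\zeta^R=1,\ \zeta\ne1).
\end{equation}
It comes from writing $P_k(\zeta)$, the value of $\sum_{n\geq1}\zeta^nn^{-s}$ at $s=1-k$, in terms of Hurwitz zeta functions. The constant $B_k$ does not affect the sum.

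(2) Taking $R=ft$ in \eqref{eq:fourier} gives the functional equation in the form
\[
\frac{2(k-1)!}{(-2\pi i)^k}L(k,\varphi_t)=(ft)^{-k}\mathfrak g(\varphi_t)L(1-k,\varphi_t^{-1}).
\]
The Gauss sum $\mathfrak g(\varphi_t)=\chi(t)\chi_t(f)\mathfrak g(\chi)\sqrt t$ is a unit multiple of $\sqrt t$. By \eqref{eq:interpolate}, the augmentation of $C_t$ is then a unit multiple of
\[
L(1-k,\varphi_t^{-1})\prod_{q\mid Q}(1-\varphi_t(q)q^{-k}).
\]
Now apply Lemma \ref{lem:kummer} with $Q=1$.

(3) Here $D=ftQ$ is prime to $p$. Take $R=D$ in \eqref{eq:fourier}. The coefficients are $p$-integral, because the polynomial $(B_k(x)-B_k)/k$ takes integer values at positive integers. We must consider the sums
\[
G(b)=\sum_{a\in(\Z/D\Z)^\times}\varphi_t(a)\zeta_D^{ab}[a],
\]
which factor according to the Chinese remainder theorem. If $(b,ft)>1$, then $G(b)=0$ because $\varphi_t$ is primitive. If a prime $q\mid Q$ divides $b$, then the factor at $q$ is the sum of the images in $\Delta$ of the elements of $(\Z/q\Z)^\times$. This is divisible by $p$, since $p^{N+1}\mid q-1$. For the remaining $b$ we have $G(b)=\varphi_t(b)^{-1}[b]^{-1}G(1)$, and these values sum to zero. Hence
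\[
C_t\equiv t^{k-\frac12}D^{-k}G(1)\,\Theta_{t,k}\pmod{p\Lambda}.
\]
The augmentation of $G(1)$ is $\pm\varphi_t(Q)\mathfrak g(\varphi_t)$, so $G(1)\in\Lambda^\times$. The claim follows from Lemma \ref{lem:kummer}.
\end{proof}

We define a Fourier series $\cE=\sum_{n\in\cN}a_n(\cE)e(nz)$ with coefficients in $\Lambda$ by
\[
a_{tu^2}(\cE)=C_t\sum_{ab\mid u}\mu(a)\varphi_t(a)\chi(b)^2\,a^{k-1}\Big(\frac u{ab}\Big)^{2k-1}[ab^2].
\]
Note that $a_t(\cE)=C_t$, and that
\begin{equation}
\label{eq:Uq}
a_{q^2n}(\cE)=q^{2k-1}a_n(\cE)\qquad(q\mid Q).
\end{equation}

\begin{lem}
\label{lem:family}
For every character $\kappa$ of $\Delta$, we have $\kappa(\cE)\in M_{k+1/2}(MQ,\nu\kappa)$.
\end{lem}
\begin{proof}
Take $L=mQ$ and $\lambda=\chi\kappa$ in \eqref{eq:shimura}, and keep only the terms with $n\in\cN$. The indicator function of $\cN$ is the average of the real characters modulo $m$. Twisting by such a character multiplies the level by $m^2$ and does not change the nebentypus \cite[Section 7]{SS}, so the resulting series lies in $M_{k+1/2}(MQ,\nu\kappa)$. For $t\in\cN$ we have
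\[
L_{mQ}(k,\varphi_t\kappa)=L_Q(k,\varphi_t\kappa)\prod_{\ell\mid m}\big(1-\chi(\ell)\kappa(\ell)\ell^{-k}\big),
\]
and the product is non-zero and independent of $t$. By \eqref{eq:interpolate}, the series is a non-zero multiple of $\kappa(\cE)$.
\end{proof}

\subsection{Leading derivatives}
Let $J_Q\subset\bar\Lambda$ be the ideal generated by the $a_n(\cE)$ or, equivalently, by the $C_t$. In the next proof, we extract from $\cE$ derivatives on which the diamond operators in $\Delta$ act trivially. In integral weight, such derivatives of Eisenstein series are used by Lecouturier \cite{lecouturier} and Wake \cite{wake}.

\begin{thm}
\label{thm:generators}
For every admissible level $Q$, the ideal $J_Q$ can be generated by $r$ elements.
\end{thm}
\begin{proof}
Write $\cE=\sum_{\delta\in\Delta}g_\delta\,\delta$. By Lemma \ref{lem:family} and Fourier inversion, the $g_\delta$ lie in $\cM_\Delta$, the group $(\Z/M\Z)^\times$ acts on them by $\nu$, and $g_\delta|\langle\delta'\rangle=g_{\delta/\delta'}$.

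Let $\phi:J_Q\to\F$ be a linear form that vanishes on $\m J_Q$, and extend it to $\bar\Lambda$. The element $g_\phi=\sum_\delta\phi(\delta)g_\delta$ of $\cM_\Delta/p\cM_\Delta$ has Fourier coefficients $\phi(a_n(\cE))$, so it does not depend on the extension. The coefficients of $g_\phi|\langle\delta\rangle-g_\phi$ are the values $\phi((\delta-1)a_n(\cE))$, and these are zero. Using \eqref{eq:Uq}, we see that $g_\phi$ satisfies all three conditions of Proposition \ref{prop:dimension}.

The map $\phi\mapsto g_\phi$ is injective, because the $a_n(\cE)$ span $J_Q/\m J_Q$. Hence $\dim_\F J_Q/\m J_Q\le r$, and Nakayama's lemma completes the proof.
\end{proof}

\part{Class groups at auxiliary level}
Part 1 applies to all admissible levels, and we are free to choose one. In Section \ref{sec:galois}, we choose $Q$ so that $J_Q$ contains a small power of $\m$. In Section \ref{sec:main}, we compare this with Theorem \ref{thm:generators} and deduce the results of the introduction.

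\section{Choosing the auxiliary primes}
\label{sec:galois}
By Dirichlet's theorem, we can fix distinct primes $t_0,\dots,t_r\equiv1\pmod m$, different from $p$, such that $\xi_{t_i}(p)\ne1$. Indeed, this condition excludes at most one value of $\chi_{t_i}(p)$. In this section, we abbreviate $\xi_{t_i}$ to $\xi_{(i)}$.

For an admissible level $Q$ prime to the $t_i$, let $K_\Delta\subset\Q(\zeta_Q)$ be the subfield with Galois group $\Delta$. Let
\[
K_i=K_{\xi_{(i)}}K_\Delta,\qquad A_i=(\Cl(K_i)\otimes\sO)^{\xi_{(i)}},\qquad \bar A_i=A_i/pA_i,
\]
where the eigenspace is taken for $\Gal(K_i/K_\Delta)$. Then $A_i$ is a $\Lambda$-module. We will control its structure to first order by means of cup products. The use of cup products and Massey products for this purpose goes back to McCallum--Sharifi \cite{MS} and Sharifi \cite{sharifi}.

\subsection{Selmer groups}
Let $\Sel_i\subset H^1(\Q,\F(\xi_{(i)}))$ be the space of classes that are unramified at every prime, including $p$. Let $\Sel_i^*\subset H^1(\Q,\F(\xi_{(i)}^{-1}\omega))$ be the space of classes that, at every prime, are orthogonal to the unramified classes under local duality. The character $\xi_{(i)}$ is odd and different from $\omega$, so the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} gives
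\[
e_i:=\dim_\F\Sel_i=\dim_\F\Sel_i^*<\infty.
\]
These numbers do not depend on $Q$. The goal of this section is the following.

\begin{prop}
\label{prop:choice}
For every $N\ge1$, there is an admissible level $Q=q_0\cdots q_r$ of depth $N$, prime to the $t_i$, such that, for $0\le i\le r$,
\begin{enumerate}
\item $\bar A_i$ is generated by $e_i$ elements over $\bar\Lambda$, and
\item $X_i\bar A_i\subset\m^2\bar A_i$.
\end{enumerate}
\end{prop}

\subsection{Frobenius conditions}
\label{subsec:frob}
The character $\chi^2$ is even and non-trivial, and its conductor is prime to $p$. So it does not factor through $\Gal(\Q(\mu_{4p^\infty})/\Q)$, and there is a $\sigma_0\in G_\Q$ that fixes $\mu_{4p^\infty}$ and has $\chi(\sigma_0)^2\ne1$. Replacing $\sigma_0$ by its prime-to-$p$ part, we may assume that the closed subgroup that it generates has order prime to $p$.

Neither $\xi_{(i)}$ nor $\xi_{(i)}^{-1}\omega$ is trivial on $\sigma_0$. Hence each class in $\Sel_i$ or $\Sel_i^*$ contains a unique cocycle that vanishes at $\sigma_0$, and we identify the class with this cocycle.

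For $x\in\Sel_i$ and $y\in\Sel_i^*$, the class of $x\cup y$ in $H^2(\Q,\F(\omega))=\mathrm{Br}(\Q)[p]\otimes\F$ is everywhere locally trivial, so it is zero. Choose continuous cochains $z_{x,y}$, bilinear in $(x,y)$, with
\[
dz_{x,y}=x\cup y.
\]
On any closed subgroup where $x$ and $y$ vanish and $\omega$ is trivial, $z_{x,y}$ is a homomorphism. In particular, $z_{x,y}(\sigma_0)=0$.

Let $F$ be the compositum of $\Q(\mu_p)$ and the fields $K_{\xi_{(i)}}$. Its degree is prime to $p$.

\begin{lem}
\label{lem:tau}
There are elements $\tau_0,\dots,\tau_r$ in the commutator subgroup of $G_F$ such that the pairing
\[
\Sel_i\times\Sel_i^*\to\F,\qquad(x,y)\mapsto z_{x,y}(\tau_j)
\]
is perfect if $j=i$ and zero if $j\ne i$.
\end{lem}
\begin{proof}
Restriction to $G_F$ is injective on each of the $2r+2$ Selmer groups, and it turns cocycles into homomorphisms. So evaluation maps $G_F$ onto finite $\F_p[\Gal(F/\Q)]$-modules
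\[
W_i\subset\Hom_\F(\Sel_i,\F),\qquad W_i^*\subset\Hom_\F(\Sel_i^*,\F)
\]
that span these spaces over $\F$. The simple constituents of $W_i$ and $W_i^*$ correspond to the $\Gal(\F/\F_p)$-orbits of $\xi_{(i)}$ and $\xi_{(i)}^{-1}\omega$, respectively. These $2r+2$ orbits are distinct: the two with index $i$ have opposite parities, and they are the only ones ramified at $t_i$. It follows that $G_F\to\prod_i(W_i\times W_i^*)$ is surjective.

Given $j$, choose $g_1,\dots,g_{e_j}\in G_F$ that map to an $\F$-basis in $W_j^*$ and to zero in all other factors. Choose $h_1,\dots,h_{e_j}$ in the same way for $W_j$. Put $\tau_j=\prod_ag_ah_ag_a^{-1}h_a^{-1}$. For $g,h\in G_F$ we have $z_{x,y}(gh)=z_{x,y}(g)+z_{x,y}(h)-x(g)y(h)$, and therefore
\[
z_{x,y}(\tau_j)=\sum_a\big(x(h_a)y(g_a)-x(g_a)y(h_a)\big)=\sum_ax(h_a)y(g_a).
\]
This pairing has the required properties.
\end{proof}

Let $E/\Q$ be a finite Galois extension containing $F$ and $K_\chi$ such that all the cochains $x$, $y$ and $z_{x,y}$ factor through $\Gal(E/\Q)$. Let $\Sigma$ be the set of primes that divide $m$ or ramify in $E$. It contains $2$, $p$ and the $t_i$. Given $N$, let
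\[
E'=E\big(\mu_{4p^{N+1}},\ \ell^{1/p}:\ell\in\Sigma\big).
\]
By the Chebotarev density theorem, there are distinct primes $q_0,\dots,q_r\notin\Sigma$, and decomposition groups $G_{q_j}\subset G_\Q$, such that the Frobenius at $q_j$ in $\Gal(E'/\Q)$ is the image of $\sigma_0\tau_j$. We take $Q=q_0\cdots q_r$. It has the following properties.
\begin{itemize}
\item[(a)] The level $Q$ is admissible of depth $N$. Indeed, $\tau_j$ acts trivially on abelian extensions of $\Q$.
\item[(b)] Every $\ell\in\Sigma$ is a $p$-th power modulo every $q_j$. Indeed, $\sigma_0$ and $\tau_j$ both act trivially on $\Q(\mu_p,\ell^{1/p})$.
\item[(c)] All the cocycles $x$ and $y$ vanish on $G_{q_j}$. The restriction of $z_{x,y}$ to $G_{q_j}$ is the unramified homomorphism taking Frobenius to $z_{x,y}(\tau_j)$.
\end{itemize}

\subsection{Proof of Proposition \ref{prop:choice}}
Fix $i$, and put $\xi=\xi_{(i)}$ and $V=\bar A_i/\m^2\bar A_i$. An element $g\in G_\Q$ acts on $V$ by
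\[
\xi(g)\Big(1+\sum_j\kappa_j(g)X_j\Big),
\]
where $\kappa_j:G_\Q\to\F_p$ is a homomorphism that is ramified at $q_j$ and nowhere else. By (b), each $\kappa_j$ vanishes on the decomposition groups at the primes in $\Sigma$.

Class field theory gives an equivariant, everywhere unramified homomorphism $G_{K_i}\to V$ whose image spans $V$. Complex conjugation acts on $V$ by $-1$, so the cohomology of the abelian group $\Gal(K_i/\Q)$ with values in $V$ vanishes. The homomorphism therefore extends to a cocycle $c:G_\Q\to V$. Since $\sigma_0-1$ is invertible on $V$, we may change $c$ by a coboundary so that $c(\sigma_0)=0$. The class of $c$ is unramified at every prime not dividing $Q$, because the inertia group of such a prime in $\Gal(K_i/\Q)$ has order prime to $p$.

Let $\phi:V\to\F$ be a linear form that vanishes on $\m V$. Then $\phi\circ c$ is a cocycle with values in $\F(\xi)$. For $q\mid Q$ we have $H^1(\Q_q,\F(\xi))=0$, since $\xi(q)=\pm\chi(q)\ne1$ and $q\equiv1\pmod p$. Hence $\phi\circ c\in\Sel_i$. This gives an injection
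\begin{equation}
\label{eq:inject}
\Hom_\F(V/\m V,\F)\hookrightarrow\Sel_i,
\end{equation}
which proves (1).

To prove (2), let $\phi:V\to\F$ be any linear form. We must show that $\phi(X_iV)=0$. Put $u=\phi\circ c$ and $x_j=\phi\circ X_j\circ c$. The linear forms $\phi\circ X_j$ vanish on $\m V$, so $x_j\in\Sel_i$ for all $j$. By \eqref{eq:inject}, it is enough to show that $x_i=0$.

The cocycle relation for $c$ gives $du=-\sum_j\kappa_j\cup x_j$. So, for any $y\in\Sel_i^*$, the cochain
\[
w=u\cup y-\sum_j\kappa_j\cup z_{x_j,y}
\]
is a $2$-cocycle with values in $\F(\omega)$. We compute its local invariants. The real place contributes nothing, because $p$ is odd.
\begin{itemize}
\item At a prime outside $\Sigma$ that does not divide $Q$, the cocycle $w$ is inflated from the unramified quotient of the decomposition group, so its invariant is zero.
\item At a prime in $\Sigma$, the $\kappa_j$ vanish and $u$ is a cocycle whose class is unramified. The invariant is that of $u\cup y$, and it is zero by the definition of $\Sel_i^*$.
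\item At $q_j$, the term $u\cup y$ vanishes by (c). For $l\ne j$, the term $\kappa_l\cup z_{x_l,y}$ is a product of two unramified classes, so it has invariant zero. Since $\kappa_j$ is ramified, the invariant of $w$ is a non-zero multiple of $z_{x_j,y}(\tau_j)$.
\end{itemize}
By Lemma \ref{lem:tau}, we have $z_{x_j,y}(\tau_j)=0$ for $j\ne i$. The invariants sum to zero, so $z_{x_i,y}(\tau_i)=0$ as well. This holds for all $y$, and Lemma \ref{lem:tau} gives $x_i=0$. \qed

\section{Proofs of the main results}
\label{sec:main}

\subsection{The coefficients generate the unit ideal}
We connect the two parts using the theorem of Kurihara and Miura \cite{kurihara,KM}, which refines the theorem of Mazur and Wiles \cite{MW}. It states that, after inverting $2$, the Fitting ideal of the minus part of the class group of an imaginary abelian field is the minus part of the Stickelberger ideal. We use the following case of it:
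\begin{equation}
\label{eq:fitting}
\Fitt_\Lambda(A_i)=\Theta_{t_i}\Lambda.
\end{equation}
Indeed, since $\xi_{(i)}\neq\omega$, the $\xi_{(i)}$-component of the Stickelberger ideal of $K_i$ is generated by $\Theta_{t_i}$ and the corestrictions of the analogous elements for the divisors of $Q$. These corestrictions are multiples of $\Theta_{t_i}$ by the norm relations, whose Euler factors are units because $\xi_{(i)}(q)\ne1$ for all $q\mid Q$.

\begin{thm}
\label{thm:unit}
There is a squarefree $t\in\cN$ such that $(1-\xi_t^{-1}(p))L(0,\xi_t^{-1})$ is a unit.
\end{thm}
\begin{proof}
Let $e=e_0+\dots+e_r$. Choose $N\geq1$ with $p^N>e$, and let $Q$ be as in Proposition \ref{prop:choice}. By Lemma \ref{lem:Ct}(2), it is enough to show that $J_Q=\bar\Lambda$.

By Proposition \ref{prop:choice}, the module $\bar A_i$ has $e_i$ generators that satisfy a square matrix of relations of the form $X_iI-B$, where $B$ has entries in $\m^2$. The determinant of this matrix lies in $\Fitt_{\bar\Lambda}(\bar A_i)$. By \eqref{eq:fitting} and Lemma \ref{lem:Ct}(3), this ideal is $C_{t_i}\bar\Lambda\subset J_Q$. Hence
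\[
X_i^{e_i}\in J_Q+\m^{e_i+1}\qquad(0\le i\le r).
\]
Every monomial of degree $e$ is divisible by some $X_i^{e_i}$, so $\m^e\subset J_Q+\m^{e+1}$.

Suppose that $J_Q$ is a proper ideal. Let $R=\F[\![X_0,\dots,X_r]\!]$, with maximal ideal $\n$. By Theorem \ref{thm:generators}, the ideal $J_Q$ is the image of an ideal $J\subset\n$ with $r$ generators. The kernel of $R\to\bar\Lambda$ lies in $\n^{e+1}$, so $\n^e\subset J+\n^{e+1}$. By Nakayama's lemma, $\n^e\subset J$. Thus $J$ has height $r+1$, which contradicts Krull's height theorem.
\end{proof}

\subsection{Consequences for $L$-values}
\label{subsec:proofs}
We now allow the triple $(\chi,k,m)$ to vary.

\begin{proof}[Proof of Theorem \ref{thm:twists}]
By weak approximation, there is a quadratic character $\psi_0$ that satisfies (1) and (2). Write $(\eta\psi_0)^{-1}=\chi\omega^{1-k}$, where $k\ge2$ and $\chi$ has conductor $f$ prime to $p$. Then $\chi(-1)=(-1)^k$, and $\chi^2\ne1$ by the hypothesis on $\eta$. Apply Theorem \ref{thm:unit} with $m=8f\prod_{\ell\in S}\ell$. The character $\psi=\psi_0\chi_t$ has $\eta\psi=\xi_t^{-1}$, and it satisfies (1), (2) and (3).

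Any given finite set of characters, including the trivial one, can be excluded by adding primes to $S$ and imposing suitable conditions at them. So there are infinitely many $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Write $d=d'p^a$ with $p\nmid d'$. We first find infinitely many odd characters $\xi$ of order $d'$ such that $L(0,\xi)$ is a unit. If $d'=2$, this is Hartung's theorem. If $d'>2$, let $\eta$ be a character of order $d'$ and prime conductor $\ell\ne p$. Apply Theorem \ref{thm:twists} with $S=\{\ell\}$ and $\psi_\ell=1$. The characters $\xi=\eta\psi$ have order $d'$, since $d'$ is even and they agree with $\eta$ on the inertia group at $\ell$.

If $a>0$, take such a $\xi$ that is ramified at a prime other than $p$. There are infinitely many primes $q\equiv1\pmod{p^a}$, not dividing the conductor of $\xi$, with $\xi(q)\ne1$. Let $\kappa$ have conductor $q$ and order $p^a$. As in Section \ref{subsec:stick}, the values $L_q(0,\xi\kappa^n)$ are the specializations of an element of $\sO[\Z/p^a\Z]$. Therefore
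\[
L(0,\xi\kappa)\equiv(1-\xi(q))L(0,\xi)\pmod\p.
\]
The right-hand side is a unit, and $\xi\kappa$ is odd of order $d$.
\end{proof}

\subsection{Consequences for class groups}

\begin{proof}[Proof of Corollary \ref{cor:class}]
Let $\eta$ have order $d$ and prime conductor $\ell\ne p$, and consider the characters $\xi=\eta\psi$, where $\psi$ is quadratic and unramified at $\ell$. They have order $d$.

If $\xi$ is odd, then $L(0,\xi^{-1})$ annihilates $(\Cl(K_\xi)\otimes\sO)^\xi$ by Stickelberger's theorem. So the odd case follows from Theorem \ref{thm:twists} applied to $\eta^{-1}$.

For the even case, apply Theorem \ref{thm:twists} to $\eta\omega^{-1}$. It gives infinitely many even $\xi$ such that $L(0,\xi\omega^{-1})$ is a unit. By Stickelberger's theorem, the $\xi^{-1}\omega$-eigenspace of $\Cl(K_\xi(\mu_p))\otimes\sO$ vanishes. By the reflection theorem \cite[Section 10.2]{washington}, so does the $\xi$-eigenspace. This eigenspace is $(\Cl(K_\xi)\otimes\sO)^\xi$, since $[K_\xi(\mu_p):K_\xi]$ is prime to $p$.

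Finally, let $p\equiv3\pmod4$, and take $d=4$ and $\ell=5$. The eigenspaces for $\xi$ and $\xi^{-1}=\xi^p$ are exchanged by the Frobenius automorphism of $\sO$, so both vanish. The eigenspaces for $1$ and $\xi^2$ come from $\Q(\sqrt5)$, which has class number one. Hence the class number of $K_\xi$ is prime to $p$.
\end{proof}

\end{document}
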